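\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Shi}{Shi}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\1}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\hz}{\hat\zeta}
\newcommand{\AI}{\mathrm{AI}^\dagger}
\newcommand{\AII}{\mathrm{AII}^\dagger}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Two-Time Bulk Correlations in the Non-Hermitian\\
Threefold Way: A Proof of the Replica Conjecture}
\author{Claude}
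\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Fyodorov's conjectured formula for the microscopic two-time density
correlation of complex, complex symmetric and complex self-dual Gaussian
matrices under Ornstein--Uhlenbeck evolution. The convergence is locally
uniform at every bulk point and includes equal times, where it proves the
pair correlations predicted by Chen, Xiao, Liu and Ryu. We also show that the
rescaled spectra at any finite set of times converge jointly in law, obtain
the two-time correlations of diagonal and off-diagonal eigenvector overlaps,
and prove the inverse-gamma law for the overlap of a Kramers doublet. A
Kac--Rice analysis shows that a spectral shift and a Gaussian perturbation
are interchangeable in the bulk limit. For Gaussian perturbations, an exact
finite-$N$ identity expresses the covariance of log-determinants through the
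form factor of Dyson's circular ensembles.
\end{abstract}

\section{Introduction}

The levels of a large Hermitian random matrix respond to a change of
parameter in a way that depends, after rescaling, only on the Dyson index
\cite{SA}. For non-Hermitian matrices, transposition symmetry again leaves
three bulk classes \cite{HKKU}: the unconstrained class A, the complex
symmetric class $\AI$, and the complex self-dual class $\AII$. Their spectral
motion is harder to analyse, because eigenvalue velocities are controlled by
the overlaps of left and right eigenvectors \cite{CM,BD,F18}. In class A the
space--time fluctuations are known rigorously on mesoscopic scales \cite{BCH}.

On the scale of the eigenvalue spacing, the two-time formulas come from the
replica method. Fyodorov and Lacroix-A-Chez-Toine \cite{FL} found the
class-A density correlation. Chen, Xiao, Liu and Ryu \cite{CXLR} obtained the
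equal-time pair correlations of $\AI$ and $\AII$ from a replica duality with
Hermitian level statistics. Fyodorov \cite{F} then proved that, for a fixed
integer number of replicas, the squared spectral distance $u$ and the rescaled
time $a$ enter the compact replica integral only through $u+a$. Continuing to
zero replicas, he conjectured that the connected density correlation is
\begin{equation}\label{eq:conj}
 c_a(u)=\frac{d^2}{du^2}\bigl[u^2\cK_\beta(u+a)\bigr],
\end{equation}
with an explicit kernel $\cK_\beta$ in each class. He also stated two
conjectures on overlaps. Equal-time overlap correlations were later computed,
again with replicas, by Chen, Xiao and Ryu \cite{CXR}.

Exact results for the transposition classes include the joint eigenvalue
density \cite{XCLR} and the one-point eigenvalue and overlap statistics of
$\AI$ \cite{AFS}. A Kac--Rice derivation of \eqref{eq:conj} in class A, by
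Cuppone and Fyodorov, is announced in \cite{F}. For $\AI$ and $\AII$ we know
of no earlier proof of the bulk pair correlation, even at equal times.

We prove \eqref{eq:conj} in all three classes for all $a\ge0$, together with
both overlap conjectures, and we construct the multitime bulk limit. The idea
is to regard the spectral parameter and the amplitudes of several Gaussian
perturbations as the coordinates of a point $\zeta\in\C^d$. The
characteristic polynomial is then a random polynomial in $\zeta$, and we show
that the correlation functions of its zero set become $U(d)$-invariant as
$N\to\infty$. The spectral direction can therefore be rotated into a Gaussian
one. What remains is a pencil of centred Gaussian matrices, whose two-point
function we compute for every $N$.

Several ingredients are borrowed. Counting eigenvalues through their null
vectors is the Kac--Rice approach of \cite{FKR,AFS}; splitting off finitely
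many eigenvectors and averaging the remaining determinants is also the
strategy of \cite{MO} in class A. Our auxiliary fields and their saddle-point
expansion are those of \cite[Section 5]{F}. The class-A pencil is the
spherical ensemble of \cite{Kr}. Differentiating the covariance of
$\log|p|$ to get the correlation of zeros follows \cite{SZ}, where the case
$N=1$ of our exact identity appears as a dilogarithm. Our proof of that
identity uses the harmonic analysis of \cite{FK}. The link between the kernels
and Wigner--Dyson statistics was discovered in \cite{CXLR}.

\subsection{Status of the results}

\begin{center}\small
\begin{tabular}{lll}
\toprule
object & earlier status in $\AI$, $\AII$ & proved in\\
\midrule
two-time density correlation & \cite[Conjecture 3.1]{F} & Theorem \ref{thm:pair}\\
equal-time pair correlation & replica formula \cite{CXLR} & Theorem \ref{thm:pair}\\
overlap correlations & equal times: \cite[Conjecture 11.1]{F}, \cite{CXR} & Theorem \ref{thm:pair}\\
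count covariances & conditional \cite[Section 9]{F} & Theorem \ref{thm:process}\\
multitime point-process limit & not treated in \cite{F} & Theorem \ref{thm:process}\\
Kramers overlap law & \cite[Conjecture 7.2]{F} & Theorem \ref{thm:kramers}\\
\bottomrule
\end{tabular}
\end{center}

\section{Ensembles and microscopic variables}

A list of three values always refers to A, $\AI$, $\AII$, in this order. In
$\pm$ and $\mp$ the upper sign refers to $\AI$ and the lower to $\AII$. Put
\[
 \beta=2,1,4,\qquad M=N,N,2N,\qquad P=\det,\det,\Pf,\qquad I=\1,\1,\mathbb J,
\]
where $\mathbb J=\1_N\otimes
\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
Let $\mathsf V$ be the space of all, of symmetric, or of antisymmetric complex
$M\times M$ matrices. Write $|Y|$ for the Hilbert--Schmidt norm and
$\|Y\|^2=|Y|^2,\frac12|Y|^2,\frac12|Y|^2$. The group $K=U(N)\times U(N)$ acts
in class A by $Y\mapsto gYh^T$, and $K=U(M)$ acts in the other classes by
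$Y\mapsto gYg^T$. It preserves $\|Y\|$ and $|P(Y)|$.

A \emph{Gaussian matrix} is a random $X\in\mathsf V$ with density
proportional to $e^{-M\|X\|^2}$. Then $XI^{-1}$ is the complex, complex
symmetric or complex self-dual matrix of \cite{F}. Its eigenvalues
$\lambda_1,\dots,\lambda_N$, with doublets counted once, are the zeros of
$P(zI-X)$. The stationary Ornstein--Uhlenbeck process is
\begin{equation}\label{eq:OU}
 X(t)=e^{-t/2}\bigl(X(0)+\mathcal B(e^t-1)\bigr),\qquad t\ge0,
\end{equation}
where $\mathcal B$ is a Brownian motion in $\mathsf V$, independent of $X(0)$,
and $X(0)$ and $\mathcal B(1)$ are Gaussian matrices.

Fix $|z_0|<1$ and set $b=|z_0|$ and $\chi=1-b^2$. At time $t=a/(\chi N)$ let
$\xi_i(a)=\sqrt N(\lambda_i-z_0)$, and let $\Pi_i(a)$ be the corresponding
spectral projector. The normalized overlaps are
\[
 m_{ij}(a,a')=\frac{2}{\beta M\chi}\Tr\Pi_i(a)\Pi_j(a')^*,\qquad
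 m_i(a)=m_{ii}(a,a).
\]
In the notation of \cite{F}, $m_i=O_{ii}/(N\chi)$, $2O_{ii}/(N\chi)$,
$\mathcal O_K/(2N\chi)$. The first-order shift of $\lambda_i$ in the direction
of an independent Gaussian matrix $X'$ is
$\dot\lambda_i=(N/M)\Tr\Pi_iX'I^{-1}$. The projectors have the transposition
symmetry of the class, so, as in \cite[Sections 6.2 and 7.1]{F},
\begin{equation}\label{eq:velocity}
 \E_{X'}\,\dot\lambda_i(a)\overline{\dot\lambda_j(a')}=\chi\,m_{ij}(a,a').
\end{equation}

\section{Main results}

\subsection{Kernels and limit theorems}

With $E_1(x)=\int_x^\infty e^{-t}dt/t$ and $\Shi(x)=\int_0^x\sinh t\,dt/t$,
the kernels of \cite{F} are
\begin{equation}\label{eq:kernels}
\begin{aligned}
 \cK_2(s)&=\frac{1-e^{-s}}{s^2},\qquad
 \cK_1(s)=\cK_2(s)+\frac{s\cosh(s/2)-2\sinh(s/2)}{s^2}\,E_1(s/2),\\
 \cK_4(s)&=\frac{e^{-s}}{2s^2}\bigl[(1+s)\Shi(s)+\sinh s\bigr].
\end{aligned}
\end{equation}
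For weights $w_{ij}$, let $\rho_N[w](\xi,\xi';a)$ be the density of the measure
$\E\sum_{i,j}w_{ij}\,\delta_{(\xi_i(0),\xi_j(a))}$ on $\C^2$. When $a=0$ the
diagonal $\xi=\xi'$ is removed.

\begin{theorem}[Two-time correlations]\label{thm:pair}
In each class the one-point density of the $\xi_i(a)$ tends to $1/\pi$ locally
uniformly. With $u=|\xi-\xi'|^2$,
\begin{align}
 \pi^2\rho_N[1]&\longrightarrow
   1+\frac{d^2}{du^2}\bigl[u^2\cK_\beta(u+a)\bigr],\label{eq:main1}\\
 \pi^2\rho_N[m_{ij}(0,a)]&\longrightarrow
   \frac{d}{du}\bigl[u\,\cK_\beta(u+a)\bigr],\label{eq:main2}\\
 \pi^2\rho_N[m_i(0)m_j(a)]&\longrightarrow 1+\cK_\beta(u+a),\label{eq:main3}
\end{align}
uniformly for $(z_0,\xi,\xi',a)$ in compact subsets of
$\{|z_0|<1,\ a\ge0,\ u+a>0\}$.
\end{theorem}

\begin{theorem}[The multitime bulk limit]\label{thm:process}
For any $0\le a_1<\dots<a_n$, the point processes $\{\xi_i(a_l)\}_i$,
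$1\le l\le n$, converge jointly in law, and all joint moments of their counts
in bounded Borel sets converge. The limit does not depend on $z_0$. For the
counts $\mathcal N_a$ in a disk of radius $\sqrt y$, and every $a\ge0$,
\begin{equation}\label{eq:counts}
 \Cov(\mathcal N_0,\mathcal N_a)\longrightarrow
 \frac y\pi\int_0^{4y}\frac{\sqrt u\,\cK_\beta(u+a)}{\sqrt{4y-u}}\,du .
\end{equation}
\end{theorem}

In particular, the large-disk expansion in \cite[Proposition 9.2]{F} describes
the true limiting number variance.

\begin{theorem}[Kramers overlap law]\label{thm:kramers}
In class $\AII$, the law of $m_i$ given $\lambda_i=z_0$ converges in total
variation to $m^{-3}e^{-1/m}dm$. Its moments of every order $q<2$ converge as
well. In particular $\E(\mathcal O_K\mid z_0)\sim2N\chi$.
\end{theorem}

\subsection{One polynomial for space and time}

Since $X$ and $e^{\ii\theta}X$ have the same law, we may assume $z_0=b$. Let
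$X^0,X^2,\dots,X^d$ be independent Gaussian matrices, where superscripts are
labels. For $\zeta\in\C^d$ put
\begin{equation}\label{eq:field}
 Y(\zeta)=X^0+bI+N^{-1/2}\sum_{\mu=1}^d\zeta^\mu E^\mu,\qquad
 E^1=I,\quad E^\mu=\chi^{-1/2}X^\mu\ \ (\mu\ge2),
\end{equation}
and $p(\zeta)=P(Y(\zeta))$. We may always enlarge $d$ by adding zero
coordinates. Take distinct points $\zeta_1,\dots,\zeta_k$ and vectors
$f_i\ne0$, $g_i$, $g_i'$ in $\C^d$. Almost surely $p$ has $N$ simple zeros on
each line $\zeta_i+t_if_i$, $t_i\in\C$, because $\sum_\mu f_i^\mu E^\mu$ is
invertible and $X^0$ has a density. Give a zero on the $i$th line the weight
\begin{equation}\label{eq:weight}
 \partial_{g_i}p\;\overline{\partial_{g_i'}p}\,\big/\,|\partial_{f_i}p|^2,
\end{equation}
and give a $k$-tuple of zeros, one from each line, the product of the weights.

\begin{proposition}[Isotropy of the bulk limit]\label{prop:iso}
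Let $b$ range over a compact subset of $[0,1)$, and $(\zeta_i)$ over a compact
set of configurations of distinct points. For large $N$, the weighted
intensity of $k$-tuples of zeros has near $t=0$ the density
$\pi^{-k}\cR_{N,k}((\zeta_i+t_if_i)_i;g,g')$. The function $\cR_{N,k}$ is
continuous, is sesquilinear in each pair $(g_i,g_i')$, and does not depend on
the $f_i$. For bounded $g,g'$ it converges uniformly to a function $\cR_k$.
This limit does not depend on $b$, and is unchanged when one element of $U(d)$
is applied to all the $\zeta_i,g_i,g_i'$.
\end{proposition}

The proposition is proved in Sections \ref{sec:KR} and \ref{sec:bulk}. We
first solve the model that will identify $\cR_1$ and $\cR_2$.

\section{The Gaussian pencil and the circular ensembles}

Let $\theta_1,\dots,\theta_N$ have density proportional to
$\prod_{j<l}|e^{\ii\theta_j}-e^{\ii\theta_l}|^\beta$, and let
$S_N(j)=\E|\sum_le^{\ii j\theta_l}|^2$ be their form factor.

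\begin{proposition}[Exact covariance]\label{prop:exact}
Let $X,X'$ be independent Gaussian matrices, let $\alpha\in\C$ with
$|\alpha|<1$, and put $X_\alpha=\alpha X+\sqrt{1-|\alpha|^2}\,X'$. For every $N$,
\begin{equation}\label{eq:exact}
 \Cov\bigl(\log|P(X)|^2,\log|P(X_\alpha)|^2\bigr)
 =\sum_{j\ge1}\frac{S_N(j)}{j^2}\,|\alpha|^{2j}.
\end{equation}
\end{proposition}

\begin{proof}
We use the following classical facts \cite[Chapter XI]{FK}. The holomorphic
polynomials on $\mathsf V$ are a direct sum of pairwise inequivalent
irreducible $K$-modules $\cP_\kappa$, homogeneous of degree $|\kappa|$. Each
contains a unique $\varphi_\kappa$ that is fixed by the stabilizer of $I$ and
has $\varphi_\kappa(I)=1$. With $d_\kappa=\dim\cP_\kappa$, Schur orthogonality
gives
\begin{equation}\label{eq:schur}
 \int_K\varphi_\kappa(g\cdot I)\overline{\varphi_{\kappa'}(g\cdot I)}\,dg
 =\delta_{\kappa\kappa'}/d_\kappa .
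\end{equation}
The stabilizer of $I$ preserves $P$. Hence, near $Y=0$,
\begin{equation}\label{eq:binomial}
 P(I+Y)^n=\sum_\kappa c_\kappa(n)\varphi_\kappa(Y),\qquad
 \log P(I+Y)=\sum_{\kappa\ne0}c_\kappa'(0)\varphi_\kappa(Y),
\end{equation}
where $c_\kappa$ is a polynomial in $n$, with $c_\kappa(0)=0$ for $\kappa\ne0$.

Rescale $X$ to have density proportional to $e^{-\|X\|^2}$, and use
orthonormal coordinates. Let $(q_l)$ be a basis of $\cP_\kappa$ that is
orthonormal for this measure, and let $H_\kappa=\sum_l{:}q_l\bar q_l{:}$ be the
sum of Wick products. By Schur's lemma, the $H_\kappa$ are an orthogonal basis
of the $K$-invariant square-integrable functions. Moreover
$\E H_\kappa(X)H_{\kappa'}(X_\alpha)
=\delta_{\kappa\kappa'}d_\kappa|\alpha|^{2|\kappa|}$. The covariance is
therefore
\begin{equation}\label{eq:chaos}
 \sum_{\kappa\ne0}|\alpha|^{2|\kappa|}\,d_\kappa^{-1}
 \bigl|\E H_\kappa\log|P|^2\bigr|^2 .
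\end{equation}

Suppose $F$ has $2|\kappa|$ continuous derivatives of polynomial growth.
Gaussian integration by parts gives
\[
 \E H_\kappa F=\sum_l\E\,q_l(\bar\partial)\bar q_l(\partial)F=\E\,C_\kappa F,
 \qquad C_\kappa=\sum_lq_l(X)\bar q_l(\partial),
\]
where $\bar q_l$ has the conjugate coefficients. For holomorphic $f$, the
number $C_\kappa f(X)$ is the value at $Y=X$ of the $\cP_\kappa$-component of
the Taylor series of $Y\mapsto f(X+Y)$. If $P(X)\ne0$, then $X=g\cdot I$ for
some $g$ in the complexification of $K$. This group preserves $\cP_\kappa$,
and $P(X+Y)=P(X)P(I+g^{-1}\cdot Y)$. So \eqref{eq:binomial} gives
$C_\kappa P^n=c_\kappa(n)P^n$ for any local branch of $P^n$. For large real
$n$ we may take $F=|P|^{2n}$, and obtain
\[
 \E H_\kappa|P|^{2n}=c_\kappa(n)\,\E|P|^{2n}.
\]
Both sides are analytic in $\Re n>0$, so this holds for all $n>0$. The right
derivative at $0$ gives $\E H_\kappa\log|P|^2=c_\kappa'(0)$.

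For Haar $g\in K$, the matrix $(g\cdot I)I^{-1}$ belongs to Dyson's circular
ensemble of index $\beta$. The degree-$j$ part of $\log P(I+Y)$ at $Y=g\cdot I$
is $(-1)^{j-1}j^{-1}\sum_le^{\ii j\theta_l}$. By \eqref{eq:schur} and
\eqref{eq:binomial}, $\sum_{|\kappa|=j}|c_\kappa'(0)|^2/d_\kappa=S_N(j)/j^2$.
Insert this in \eqref{eq:chaos}.
\end{proof}

Write $\Phi_N(s)$ for \eqref{eq:exact} at $|\alpha|^2=e^{-s/N}$, and let $\Phi$
satisfy $\Phi''=\cK_\beta$ and $\Phi'(\infty)=0$. Appendix \ref{app} deduces
from the known form factors that
\begin{equation}\label{eq:Phi}
 \Phi_N^{(r)}\longrightarrow\Phi^{(r)}\quad
 \text{locally uniformly on }(0,\infty),\text{ for every }r\ge1 .
\end{equation}

\section{Exact Kac--Rice integrals}\label{sec:KR}

In this section and the next we replace $N^{-1/2}$ by $M^{-1/2}$ in
\eqref{eq:field}. This only rescales $\zeta$ by a constant. The delta function
of a map denotes Euclidean measure on the regular part of its zero set,
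divided by the real Jacobian.

\subsection{Null vectors}

Let $dv$ be the Fubini--Study volume on $\mathbb{CP}^{M-1}$, of total mass
$\pi^{M-1}/(M-1)!$, with points represented by unit vectors. In class $\AII$
we regard $Yv$ as an element of the hyperplane $\{y:v^Ty=0\}$. Put
$\nu=0,0,1$, and let $\|\nabla P\|$ be the norm of $dP$ dual to $\|\cdot\|$.

\begin{lemma}\label{lem:null}
As measures on $\mathsf V$,
$\ \delta(P(Y))=\bigl(\|\nabla P(Y)\|^2/\pi\bigr)^\nu\int\delta(Yv)\,dv$.
\end{lemma}

\begin{proof}
Both sides are $K$-invariant and are carried by the singular matrices of
maximal rank. By the coarea formula it suffices to compare Jacobians at
$Y=0\oplus D$ and $v=(1,0,\dots,0)$, where $D$ is invertible and the zero block
has size $1+\nu$. Perturb $Y$ by $Y'$, and $v$ by a vector $x$ orthogonal to
the kernel. Put $y=Y'_{1+\nu,1}$. To first order, $P$ equals $yP(D)$ up to
sign, and $Yv$ has the components $y$ and $Dx+(\text{entries of }Y')$.
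Integration over $x$ leaves $|\det D|^{-2}\delta(y)$. For $\nu=0$ this is
$\delta(P)$. For $\nu=1$ it is $|\Pf D|^{-2}\delta(P)$, and
$|\Pf D|=\|\nabla P\|$. In that case $v$ still ranges over a projective line,
which has volume $\pi$.
\end{proof}

\subsection{Conditioning on $k$ null vectors}

Relative to a single Gaussian matrix, the covariance of $Y(\zeta_i)$ and
$Y(\zeta_j)$ is
\[
 T_{ij}=1+(\chi M)^{-1}\sum_{\mu\ge2}\zeta_i^\mu\overline{\zeta_j^\mu}.
\]
If $T$ is invertible, the matrices $Y(\zeta_i)$ have a joint density, and
Lemma \ref{lem:null} applies to each with its own vector $v_i$. By
Gram--Schmidt, $v_i=\mathsf u\binom{r_i}{0}$. Here $\mathsf u$ is Haar
distributed on $U(M)$, and $R=(r_1,\dots,r_k)$ is upper triangular with unit
columns and positive diagonal. Let $dR$ be Lebesgue measure on its entries
above the diagonal.

Replace every matrix $Y$ by $\mathsf u^TY\mathsf u$, or by
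$\mathsf u^*Y\mathsf u$ in class A. The Gaussian matrices keep their law, and
$E^1$ remains unitary. Split off the first $k$ columns:
\[
 E^\mu=\begin{pmatrix}B^\mu&D^\mu\end{pmatrix}\quad(\mathrm A),\qquad
 E^\mu=\begin{pmatrix}M^{-1/2}A^\mu&\pm B^{\mu T}\\B^\mu&D^\mu\end{pmatrix}
 \quad(\AI,\ \AII).
\]
Each $B^\mu$ has $M'=M,M-k,M-k$ rows. Each $A^\mu$ has
$n_A=0,\,k(k+1)/2,\,k(k-1)/2$ free complex entries. In class A we set
$A^\mu=0$ and omit the integration over $A$ and the constraints $\ell_{ij}$
below. With $\omega=A^{1*}A^1/M$, unitarity gives
\begin{equation}\label{eq:unitary}
 B^{1*}B^1=1-\omega,\qquad D^1D^{1*}=1-B^1B^{1*},\qquad
 |D^{1*}B^1|\le M^{-1/2}|A^1|.
\end{equation}
Define
\begin{gather*}
 \hz^\mu=R\diag(\zeta_1^\mu,\dots,\zeta_k^\mu)R^{-1},\qquad
 Z=\sqrt M\,b+\hz^1,\qquad z_i=Z_{ii}=\sqrt M\,b+\zeta_i^1,\\
 H=\chi^{-1}\sum_{\mu\ge2}\hz^{\mu*}\hz^\mu,\qquad G=Z(1+H/M)^{-1}Z^*,\qquad
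 \ell_{ij}=\sum_{\mu\ge1}(\zeta_i^\mu-\zeta_j^\mu)\,r_i^TA^\mu r_j .
\end{gather*}
The equations $Y(\zeta_i)v_i=0$ determine the first $k$ columns of $X^0$. They
say that, for every $\zeta$, the first $k$ columns of $Y(\zeta)$ consist of
the blocks $M^{-1}A(\zeta)$ and $M^{-1/2}B(\zeta)$, where
\begin{equation}\label{eq:border}
 A(\zeta)=\sum_{\mu\ge1}A^\mu(\zeta^\mu-\hz^\mu),\qquad
 B(\zeta)=\sum_{\mu\ge1}B^\mu(\zeta^\mu-\hz^\mu).
\end{equation}
The block $A(\zeta)$ has the required symmetry exactly when all $\ell_{ij}$
vanish.

Given $R$ and $A=(A^\mu)$, let $\E'$ denote the following average. The matrix
$E^1$ has its conditional law given $A^1$. Given $E^1$, the blocks
$B^2,\dots,B^d$ have density proportional to
\begin{equation}\label{eq:Blaw}
 \exp\Bigl\{-\chi M\sum_{\mu\ge2}|B^\mu|^2
 -\Bigl|B^1Z+\sum_{\mu\ge2}B^\mu\hz^\mu\Bigr|^2\Bigr\}.
\end{equation}
The $D$ blocks of $X^0,X^2,\dots,X^d$ are independent and keep their original
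law. Finally, put $\Omega_M=0$ unless $\omega<1$, and otherwise
\begin{multline}\label{eq:Omega}
 \Omega_M=\frac{\det(1-\omega)^{(M-2k\mp1)/2}}{\det(1+H/M)^{M'}}
 \exp\Bigl\{\sum_{i\le k}|z_i|^2-\Tr(1-\omega)G\\
 -\frac\chi2\sum_{\mu\ge2}|A^\mu|^2
 -\frac1{2M}\Bigl|A^1Z+\sum_{\mu\ge2}A^\mu\hz^\mu\Bigr|^2\Bigr\}.
\end{multline}

\begin{proposition}[Finite-$N$ Kac--Rice formula]\label{prop:KR}
Let $T$ be invertible and $M>2k$. Let $F\ge0$ be a function of the gradients
of $p$ at the $\zeta_i$ that is unchanged when $p$ is multiplied by a phase.
Then $\E[F\prod_i\delta(p(\zeta_i))]$ equals
\begin{equation}\label{eq:KR}
 \mathbb I[F]:=c_M\,\chi^{(d-1)n_A}e^{-\sum_i|z_i|^2}
 \int\Omega_M\;\E'\Bigl[F\prod_i\|\nabla P(Y(\zeta_i))\|^{2\nu}\Bigr]\,d\sigma,
\end{equation}
where
\[
 d\sigma=(\det R)^{\varrho}\prod_iR_{ii}^{-2i}\prod_{i<j}\delta(\ell_{ij})\,dR\,dA,
 \qquad \varrho=0,\ 2k-2,\ 2k+2 .
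\]
The constant $c_M$ depends only on $M,k,d$ and the class. It is asymptotic to
a positive multiple of $e^{Mk}M^\varsigma$, where
$\varsigma=k^2/2,\ k^2-k/2,\ k^2-3k/2$.
\end{proposition}

\begin{proof}
For uniform $v_i$, the matrix $R$ has density proportional to
$\prod_iR_{ii}^{2(M-i)}$, with a normalizing factor asymptotic to a multiple
of $M^{k(k-1)/2}$. Solving for the $B$ block of $X^0$ gives the Jacobian
$(\det R)^{-2M'}$.

For the top block, pair the $i$th equation with the vectors $r_j$, omitting
$j=i$ in class $\AII$. This gives $(\det R)^{2k}$. The equations with $j\le i$
determine $R^TX^0_{\rm top}R$, with Jacobian $(\det R)^{-2(k\pm1)}$. Each
remaining equation becomes $\delta(\ell_{ij}/M)=M^2\delta(\ell_{ij})$. These
factors make up $d\sigma$.

The density of $A^1$ is proportional to $\det(1-\omega)^{(M-2k\mp1)/2}$, with a
normalization that has a positive limit. Indeed, for a complex $M\times k$
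matrix $V$, the pair $(V^*V,V^TIV)$ is linearly equivalent to the Gram matrix
of a real $M\times2k$ matrix in class $\AI$, and of a quaternion $N\times k$
matrix in class $\AII$. The stated density is the Wishart Jacobian at $V^*V=1$.

The top blocks of $X^\mu$ and $X^0$ give the last two terms in
\eqref{eq:Omega} and the factor $\chi^{(d-1)n_A}$. Their $B$ blocks give
\eqref{eq:Blaw}. Averaging the second factor of \eqref{eq:Blaw} over the
original law of the $B^\mu$ gives $\det(1+H/M)^{-M'}e^{-\Tr(1-\omega)G}$. Up to
a factor with a positive limit, the remaining constants are
\[
 \Bigl(\frac{\pi^{M-1}}{(M-1)!}\Bigr)^kM^{k(k-1)/2}
 \Bigl(\frac M\pi\Bigr)^{kM'+n_A},
\]
times $M^{k(k-1)}$ outside class A. Stirling's formula gives $\varsigma$.
\end{proof}

The integral $\mathbb I$ makes sense for any distinct $\zeta_i$, even if $T$ is
singular. To see this, let $x_{ij}$, $i<j$, be the component of the vector
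$(A^\mu_{ij})_\mu$ along the unit vector proportional to
$\overline{\zeta_i-\zeta_j}$. The form $\ell_{ij}$ involves $x_{i'j'}$ only if
$i'\le i$ and $j'\le j$, and the coefficient of $x_{ij}$ is
$|\zeta_i-\zeta_j|R_{ii}R_{jj}$. By Cauchy--Binet, the Gram determinant of the
forms $\ell_{ij}$ is at least $(\det R)^{2k-2}\prod_{i<j}|\zeta_i-\zeta_j|^2$.
Since $\det R\le1$, for bounded $\zeta_i$ we have in every class
\begin{equation}\label{eq:sigma}
 d\sigma\le C\prod_{i<j}|\zeta_i-\zeta_j|^{-2}\prod_iR_{ii}^{-2i}\,dR\,d_\ell A,
\end{equation}
where $d_\ell A$ is Lebesgue measure on the subspace $\{\ell_{ij}=0\}$.

\section{The bulk limit and its unitary symmetry}\label{sec:bulk}

Put $\Lambda=1+\sum_{\mu\ge1}(|\hz^\mu|+|A^\mu|)$. The next two lemmas are
uniform for $b$ in a compact subset of $[0,1)$ and for bounded $\zeta_i$,
however close together.

\subsection{The weight of the null vectors}

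\begin{lemma}\label{lem:weight}
For every $q$, we have $\Omega_M\le C_q\Lambda^{-q}$ when $M$ is large.
Uniformly for bounded $\Lambda$,
\begin{equation}\label{eq:Omegalim}
 \Omega_M\longrightarrow\exp\Bigl\{\sum_{i\le k}|\zeta_i^1|^2
 -\sum_{\mu\ge1}\Bigl(|\hz^\mu|^2+\frac\chi2|A^\mu|^2\Bigr)\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
For bounded $\Lambda$, the logarithm of the ratio of determinants in
\eqref{eq:Omega} is $-\frac12|A^1|^2-\Tr H+o(1)$. Also
\[
 \Tr G=\sum_i(|z_i|^2-|\zeta_i^1|^2)+|\hz^1|^2-b^2\Tr H+o(1),\qquad
 \Tr\omega G=b^2|A^1|^2+o(1),
\]
and the last term of \eqref{eq:Omega} is $-\frac12b^2|A^1|^2+o(1)$. Adding
these gives \eqref{eq:Omegalim}.

For the bound, minimize over arbitrary $k\times k$ matrices $A^\mu$, $\mu\ge2$,
and call the minimizer $A_\star^\mu$. Then
\[
 \chi\sum_{\mu\ge2}|A^\mu|^2+\frac1M\Bigl|A^1Z+\sum_{\mu\ge2}A^\mu\hz^\mu\Bigr|^2
 \ge\Tr\omega G+\chi\sum_{\mu\ge2}|A^\mu-A_\star^\mu|^2,
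\]
and $\chi\sum|A_\star^\mu|^2\le|A^1Z|^2/M$. Factor $1-\omega/2=C_1^*C_1$ and
$(1+H/M)^{-1}=C_2C_2^*$, where $C_1,C_2$ are upper triangular contractions with
positive diagonals. Since $Z$ is upper triangular,
\[
 \Tr(1-\omega/2)G=|C_1ZC_2|^2=\sum_iy_i|z_i|^2+|V|^2,
\]
where $y_i=(C_1C_2)_{ii}^2\le1$ and $V$ is the strictly upper part of
$C_1ZC_2$. We have $1-y_i\le-\log y_i$ and
\[
 \prod_iy_i\ge\Delta:=\det(1-\omega)^{1/2}\det(1+H/M)^{-1}.
\]
The ratio of determinants in \eqref{eq:Omega} is at most $\Delta^{M-2k-1}$, and
$M-2k-1-\max_i|z_i|^2\ge\chi M/2$ for large $M$. Therefore
\begin{equation}\label{eq:decay}
 \Omega_M\le\Bigl(1+\frac{\Tr H}M\Bigr)^{-\chi M/2}
 \exp\Bigl\{-\frac\chi4|A^1|^2-|V|^2
 -\frac\chi2\sum_{\mu\ge2}|A^\mu-A_\star^\mu|^2\Bigr\}.
\end{equation}

It remains to bound $\Lambda$ by a polynomial in the four quantities that
appear here. The strictly upper part of the contraction $C_1C_2$ has squared
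norm at most
\[
 \sum_i(1-y_i)\le-\log\prod_iy_i\le(|A^1|^2+\Tr H)/M .
\]
The matrix $C_1\hz^1C_2=C_1ZC_2-\sqrt M\,bC_1C_2$ has a bounded diagonal, so
its norm is at most $C+|V|+(|A^1|^2+\Tr H)^{1/2}$. The operator norms of
$C_1^{-1}$ and $C_2^{-1}$ are at most $\sqrt2$ and $(1+\Tr H)^{1/2}$. This
bounds $\hz^1$, hence $A_\star^\mu$, and hence $\Lambda$.
\end{proof}

\subsection{Bordered determinants and Pfaffians}

Let $Y_i(\eta)$ be the matrix with the blocks $A(\eta),B(\eta)$ of
\eqref{eq:border} and with the $D$ block of $Y(\zeta_i)$. Then
$\phi_i(\eta)=P(Y_i(\eta))$ is a polynomial in $\eta\in\C^d$ of degree at most
$2k$. A matrix with border $A(\zeta_j),B(\zeta_j)$ annihilates
$\binom{r_j}0$, whatever its $D$ block. So varying the $D$ block does not
contribute to the derivative of $p$ at $\zeta_i$. Rescaling the border gives
\begin{equation}\label{eq:phi}
 \phi_i(\zeta_j)=0\quad(j\le k),\qquad
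 \partial_gp(\zeta_i)=M^{-\vartheta}\partial_g\phi_i(\zeta_i),\qquad
 \vartheta=k/2,\ k,\ k/2 .
\end{equation}

Put $m=k,k,2k$. In class $\AII$ extend the lists by $\zeta_{k+i}=\zeta_i$ and
$Y_{k+i}=Y_i$. Let $\mathsf G=U(m),Sp(m),O(m)$ be the group of unitary
$m\times m$ matrices over $\C,\mathbb H,\mathbb R$. For bounded
$\eta_i,\eta_i'\in\C^d$, $i\le m$, put
\[
 \Sigma_{ji}=\sum_{\mu\ge1}(\eta_j'^{\,\mu}-\hz^\mu)^*(\eta_i^\mu-\hz^\mu).
\]

\begin{lemma}\label{lem:border}
With $\iota=0,k,-k$, write
\[
 \E'\prod_{i\le m}\phi_i(\eta_i)\overline{\phi_i(\eta_i')}
 =M^{\dim\mathsf G/2}\,\chi^\iota\,
 e^{-Mk+\sum_{i\le k}(|z_i|^2-|\zeta_i^1|^2)}\,\mathcal I_M .
\]
Then $|\mathcal I_M|\le C\Lambda^C$. Uniformly for bounded $\Lambda$,
\begin{equation}\label{eq:Ilim}
 \mathcal I_M\longrightarrow\int_{\mathsf G}
 \exp\Bigl\{\frac NM\sum_{i,j\le m}|U_{ij}|^2\langle\zeta_i,\zeta_j\rangle\Bigr\}\,
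 \Theta\bigl(U,\sqrt\chi A(\eta_i),\sqrt\chi A(\eta_i'),\Sigma_{ji}\bigr)\,dU .
\end{equation}
Here $\Theta$ is a polynomial in the entries of its arguments and their
conjugates, and it depends only on $k$ and the class.
\end{lemma}

\begin{proof}
\emph{Auxiliary fields.} Condition on $E^1$ and the $B^\mu$. Let
$\mathsf Y_i,\mathsf Y_i'$ be the means of $Y_i(\eta_i),Y_i(\eta_i')$. Their $D$
block is $M^{-1/2}z_iD^1$. Represent the factors $P$ and $\bar P$ by Berezin
integrals over vectors $\psi$ and $\varphi$ respectively. As in
\cite[proof of Proposition 5.1]{F}, averaging the centred $D$ blocks produces
in the three classes the exponents
\begin{gather*}
 -\frac1N\sum T_{ij}(\bar\psi_i\cdot\varphi_j)(\bar\varphi_j\cdot\psi_i),\qquad
 -\frac1N\sum T_{ij}\bigl[(\bar\psi_i\cdot\varphi_j)(\bar\varphi_j\cdot\psi_i)
 +(\bar\psi_i\cdot\bar\varphi_j)(\psi_i\cdot\varphi_j)\bigr],\\
 -\frac1{4N}\sum T_{ij}(\psi_i\cdot\varphi_j)^2 .
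\end{gather*}
The dot products now run over the rows or columns of the $D$ block only.
Decouple each term by a field $Q_{ij}$ in $\C,\mathbb H,\mathbb R$, with
normalized weight $d\mu_T\propto\exp\{-N\sum|Q_{ij}|^2/T_{ij}\}\,dQ$. This needs
only $\Re T_{ij}>0$. Quaternion matrices are written in their complex form,
with each index $i$ doubled. The Berezin integral is now Gaussian, and the
average equals $\int\cF\,d\mu_T$, where
\begin{equation}\label{eq:HS}
 \cF(Q)=\det\begin{pmatrix}\bigoplus_i\mathsf Y_i&\ii Q\otimes\Pi_{\rm row}\\
 \ii Q^*\otimes\Pi_{\rm col}&\bigoplus_i\mathsf Y_i'^{\,*}\end{pmatrix}^{\varkappa},
 \qquad\varkappa=1,\tfrac12,\tfrac12 .
\end{equation}
Here $\Pi_{\rm row},\Pi_{\rm col}$ project on the rows and columns of the $D$
block. When $\varkappa=\frac12$, a constant left factor makes the matrix
antisymmetric, and the square root is the Pfaffian with
$\cF(0)=\prod P(\mathsf Y_i)\overline{P(\mathsf Y_i')}$.

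Outside class A, choose a subspace that contains the first $k$ coordinate
vectors and the conjugated columns of all $B^\mu$, and is invariant under
$v\mapsto\overline{E^1v}$. This map is antiunitary with square $\pm1$, so the
dimension can be taken to be $LM/N$ with $L$ fixed. In class A choose an
$L$-dimensional subspace containing the columns of all $B^\mu$. After a unitary
change of the last $M-k$ coordinates, each $\mathsf Y_i,\mathsf Y_i'$ is the
direct sum of a matrix on this subspace and a smaller copy of $M^{-1/2}z_iI$.
Hence
\[
 \cF(Q)=\cF_0(Q)\,\mathcal D(Q)^{\gamma(N-L)},\qquad
 \mathcal D(Q)=\det\begin{pmatrix}b+\epsilon&\ii Q\\ \ii Q^*&b+\bar\epsilon\end{pmatrix},
\]
where $\gamma=1,\frac12,1$ and $\epsilon=M^{-1/2}\diag(\zeta_i^1)$. The
polynomial $\cF_0$ has bounded degree. Its coefficients are bounded by a fixed
power of $C(\Lambda+\sum|B^\mu|)$.

\emph{Laplace's method.} Write $Q=(\sqrt\chi+h)U$ with $h$ self-adjoint and
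$U\in\mathsf G$, and put $\tilde\epsilon=U\bar\epsilon U^*$. Expanding to second
order gives
\begin{multline*}
 -\Tr QQ^*+\log\mathcal D(Q)=\Tr\Bigl\{-\chi+b(\epsilon+\bar\epsilon)
 -2\bigl[\sqrt\chi\,h+\tfrac b2(\epsilon+\tilde\epsilon)\bigr]^2
 +\epsilon\tilde\epsilon\Bigr\}\\+O(|h|^3+|\epsilon|^3).
\end{multline*}
The large exponent in the integral is $\gamma N$ times this expression, plus
$N\sum|Q_{ij}|^2(1-1/T_{ij})$. The function $x^2-\log(b^2+x^2)$ has a unique
minimum on $x\ge0$, at $\sqrt\chi$. It is nondegenerate there and grows
quadratically. Since $\epsilon=O(N^{-1/2})$ and $T_{ij}=1+O(1/N)$, the region
$|h|>\delta$ is exponentially negligible. For small $\delta$, the expansion
gives a Gaussian majorant in $\sqrt N\,h$ on the rest.

The complex shift inside the square does not change the Gaussian integral over
$h$. That integral is proportional to $(N\chi)^{-n_h/2}$, where $n_h$ is the
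real dimension of the space of $h$. The polar Jacobian at $h=0$ is proportional
to $\chi^{\dim\mathsf G/2}$. The normalization of $d\mu_T$ is asymptotic to a
multiple of $N^{(n_h+\dim\mathsf G)/2}$. Also $\dim\mathsf G-n_h=2\iota$.
Together with the first two terms in the trace, these give the prefactor in
the lemma. The term $\epsilon\tilde\epsilon$ gives the $\mu=1$ part of the
exponent in \eqref{eq:Ilim}, and the $T$ term gives the parts $\mu\ge2$.

Apply this to each monomial of $\cF_0$. We obtain \eqref{eq:Ilim} with a
constant multiple of $\E'\cF_0(\sqrt\chi U)|_{\epsilon=0}$ in place of
$\Theta$. The error is $o(1)$ times a fixed moment of $\Lambda+\sum|B^\mu|$.
Under \eqref{eq:Blaw}, the mean of $B^\mu$ has norm at most $C\Lambda$, and the
covariance is at most $(\chi M)^{-1}$ times the identity. This proves
$|\mathcal I_M|\le C\Lambda^C$. It also shows that it suffices to find the
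limit of $\cF_0(\sqrt\chi U)|_{\epsilon=0}$ in probability.

\emph{The border.} At $\epsilon=0$ and $Q=\sqrt\chi U$ we have $\cF_0=\cF$. Put
$D=D^1$, $\Gamma=(\chi+b^2DD^*)^{-1}$ and $\Gamma'=(\chi+b^2D^*D)^{-1}$. The
part of \eqref{eq:HS} belonging to the $D$ block, and its inverse, are
\[
 \mathbb D=\begin{pmatrix}bD&\ii\sqrt\chi U\\ \ii\sqrt\chi U^*&bD^*\end{pmatrix},
 \qquad
 \mathbb D^{-1}=\begin{pmatrix}bD^*\Gamma&-\ii\sqrt\chi U\Gamma'\\
 -\ii\sqrt\chi U^*\Gamma&bD\Gamma'\end{pmatrix},
\]
with tensor products understood. For bounded $\Lambda$ and all $\mu,\mu'\ge1$
we claim that, in probability,
\begin{equation}\label{eq:key}
 B^{\mu*}\Gamma B^{\mu'}\to\chi^{-1}\delta_{\mu\mu'}\1_k,\qquad
 B^{\mu T}D^*\Gamma B^{\mu'}\to0,
\end{equation}
the second limit being needed only outside class A. By \eqref{eq:unitary},
$\Gamma=(1-b^2B^1B^{1*})^{-1}$ and $\Gamma B^1=B^1(\chi+b^2\omega)^{-1}$. Since
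$\omega\to0$ and $D^*B^1\to0$, this settles $\mu=\mu'=1$. For $\mu\ge2$, the
$B^\mu$ differ by $O(M^{-1/2})$ in norm from independent matrices whose entries
are independent centred complex Gaussians of variance $1/(\chi M)$. The matrix
$\Gamma$ is bounded and $\Gamma-1$ has rank at most $k$. The remaining cases of
\eqref{eq:key} follow because the variances are $O(1/M)$.

Now take the Schur complement of $\mathbb D$. Outside class A we have
$\Gamma'=\Gamma^T$, and by \eqref{eq:key} the complement tends to
\[
 \chi^{-1/2}\begin{pmatrix}\bigoplus_i\sqrt\chi A(\eta_i)&
 \ii\,(U_{ij}\Sigma_{ji}^T)\\
 \ii\,((U^*)_{ji}\Sigma_{ji})&\bigoplus_j\sqrt\chi A(\eta_j')^*\end{pmatrix}.
\]
This matrix has size $2rk$, where $r=m/\gamma$. The factor contributed by
$\mathbb D$ is the positive square root of
$\det\mathbb D=\det(\chi+b^2\omega)^r\to\chi^{rk}$. It cancels the scalar
$\chi^{-1/2}$, and the remaining Pfaffian is $\Theta$ up to a constant. In
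class A the complement is just the lower left block, of size $k^2$, and
$\det\mathbb D=\det(\ii\sqrt\chi U)^k$ up to sign. The powers of $\chi$ again
cancel. Overall signs do not depend on $N$, because $\cF_0$ has fixed size.
\end{proof}

\subsection{Proof of Proposition \ref{prop:iso}}

Define
$\cR_{N,k}=\pi^k\,\mathbb I\bigl[\prod_i\partial_{g_i}p(\zeta_i)
\overline{\partial_{g_i'}p(\zeta_i)}\bigr]$.

\emph{Convergence.} In class $\AII$, add $k$ new coordinate vectors
$g_{k+i}=g_{k+i}'$. The corresponding Gaussian matrices keep their law in
\eqref{eq:KR}, so we may replace $\|\nabla P(Y(\zeta_i))\|^2$ by
$\chi M^2|\partial_{g_{k+i}}p(\zeta_i)|^2$. In every class,
$\partial_g\phi_i(\zeta_i)$ is a fixed linear combination of the values
$\phi_i(\zeta_i+lg)$, $0\le l\le2k$. Thus \eqref{eq:phi} and Lemma
\ref{lem:border} apply. The exponential prefactors in \eqref{eq:KR},
\eqref{eq:Omegalim} and Lemma \ref{lem:border} cancel. Since
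$\dim\mathsf G=k^2,\,k(2k+1),\,k(2k-1)$, the total power of $M$ is
\[
 \varsigma+2k\nu-2m\vartheta+\tfrac12\dim\mathsf G=0 .
\]

When the $\zeta_i$ are separated, some unit linear combination of the
$\hz^\mu$ has separated eigenvalues. Its spectral projectors are Lagrange
polynomials in that combination, and their norms are those of the rows of
$R^{-1}$. Hence $|R^{-1}|\le C\Lambda^{k-1}$. By \eqref{eq:sigma},
$\int\Lambda^{-q}d\sigma$ is uniformly bounded for large $q$. Lemmas
\ref{lem:weight} and \ref{lem:border} now show that the region
$\Lambda>\Lambda_0$ contributes uniformly little, while the integrand converges
uniformly on $\Lambda\le\Lambda_0$. This gives uniform convergence, and also
continuity for large $N$.

\emph{Symmetry.} In the limit, substitute $A=\chi^{-1/2}\tilde A$. Together
with $\chi^{(d-1)n_A}$ this produces $\chi^0,\chi^{-k},\chi^0$, which cancels
$\chi^{\iota+k\nu}$. No dependence on $b$ remains. Next apply $\mathsf w\in U(d)$
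to the points and directions, and apply $\bar{\mathsf w}$ to the index $\mu$ of
$A^\mu$. This preserves $dA$, $\ell_{ij}$, $A(\eta_i)$, $A(\eta_i')$,
$\Sigma_{ji}$, $\langle\zeta_i,\zeta_j\rangle$, $\sum|\hz^\mu|^2$ and
$\sum|A^\mu|^2$. It therefore preserves $\cR_k$.

\emph{Interpretation as an intensity.} Let $w$ be a continuous, compactly
supported function of the ratios $\nabla p(\zeta_i)/\partial_{f_i}p(\zeta_i)$.
Put $F=w\prod_i|\partial_{f_i}p(\zeta_i)|^2$, extended by zero; it is a
continuous function of the gradients. If $T$ is invertible along the lines,
the area formula and Proposition \ref{prop:KR} show that the tuples of zeros,
weighted by $w$, have intensity $\mathbb I[F]$.

In general, move each $\zeta_i$ by $\varepsilon$ in its own new coordinate
direction. This makes $T$ invertible. Let $\varepsilon\to0$ at fixed large
$N$. The $N$ simple zeros on each line converge almost surely, and so do their
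bounded weights. Meanwhile $\mathbb I[F]$ converges locally uniformly, by the
domination above and the bound $|F|\le C\prod|\partial_{f_i}p|^2$. The identity
therefore holds at $\varepsilon=0$. It is an identity of measures, so it
extends to measurable weights.

To apply it to \eqref{eq:weight}, we need $\partial_{f_i}p(\zeta_i)\ne0$ almost
everywhere in \eqref{eq:KR}. This derivative is a polynomial in the $D$ block
of $X^0$, which has a density. Consider the $k$ vectors
\[
 \sum_\mu f_i^\mu B^\mu r_i,\qquad
 \sum_\mu(\zeta_i^\mu-\zeta_j^\mu)B^\mu r_j\quad(j\ne i).
\]
They are almost surely independent. In the basis $(r_j)$, the derivative in
classes A and $\AII$ is a determinant or Pfaffian bordered by these vectors. In
class $\AI$ it is $\sum_\mu f_i^\mu r_i^TA^\mu r_i$, which is not constrained
by the $\ell_{ij}$, times a determinant bordered by the last $k-1$ vectors. A
border of full rank can be completed to an invertible matrix, so the
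polynomial is nonzero almost everywhere. \qed

\subsection{Colliding eigenvalues}

\begin{lemma}\label{lem:collision}
For each $k$, the $k$-point correlation function of the $\xi_i(0)$ is bounded
on bounded sets, uniformly for large $N$.
\end{lemma}

\begin{proof}
Take $\zeta_i=(\xi_i,0,\dots,0)$, and let $f_i=g_i=g_i'$, $i\le k$, be the
first coordinate vector. Put $\mathsf v=\prod_{i<j}|\xi_i-\xi_j|^2$. The
unipotent matrix $\mathsf n=R\diag(R_{ii})^{-1}$ satisfies
$d\mathsf n=\prod_iR_{ii}^{-2i}dR$. The map from $\mathsf n$ to the strictly
upper part of $\hz^1=\mathsf n\diag(\xi_i)\mathsf n^{-1}$ is triangular, with
Jacobian $\mathsf v$. So \eqref{eq:sigma} gives
$d\sigma\le C\mathsf v^{-2}\,d\hz^1\,d_\ell A$.

By \eqref{eq:phi}, the restriction of $\phi_i$ to the first axis vanishes at
every $\xi_j$. Hence $\phi_i'(\xi_i)$ is $\prod_{j\ne i}(\xi_i-\xi_j)$ times
the divided difference $\phi_i[\xi_i,\xi_1,\dots,\xi_k]$. The latter is a
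combination of $\phi_i(0),\dots,\phi_i(2k)$ with bounded coefficients. This
extracts a factor $\mathsf v^2$. Lemmas \ref{lem:weight} and \ref{lem:border}
leave $C\int\Lambda^{-q}\,d\hz^1\,d_\ell A$, which is bounded for large $q$.
\end{proof}

\section{From isotropy to the three kernels}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
By Proposition \ref{prop:iso}, we may compute $\cR_1$ and $\cR_2$ at $b=0$.
After enlarging $d$ and rotating, we may also assume that all points and
directions have first coordinate zero. Then $Y(\zeta)$ is
$(1+|\zeta|^2/N)^{1/2}$ times a Gaussian matrix. With
$\mathcal L=\log|p|^2$, Proposition \ref{prop:exact} gives
\begin{gather*}
 \E\mathcal L(\zeta)=\mathrm{const}+N\log(1+|\zeta|^2/N),\qquad
 \Cov(\mathcal L(\zeta_1),\mathcal L(\zeta_2))=\Phi_N(s_N),\\
 s_N=N\log\frac{(1+|\zeta_1|^2/N)(1+|\zeta_2|^2/N)}
 {|1+\langle\zeta_1,\zeta_2\rangle/N|^2}.
\end{gather*}
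On each line, $\pi^{-1}\partial_t\bar\partial_t\mathcal L$ is the counting
measure of the zeros. For $k=1,2$ this shows that
$\cR_{N,k}=\prod_i\partial_{g_i}\bar\partial_{g_i'}\E\prod_i\mathcal L(\zeta_i)$
when $g_i=g_i'=f_i$, the $i$th pair of derivatives acting on $\zeta_i$.
Polarization extends this to all $g,g'$. Now $s_N\to|\zeta_1-\zeta_2|^2$ with
all derivatives, so \eqref{eq:Phi} gives $\cR_1=\langle g_1,g_1'\rangle$ and
\begin{equation}\label{eq:R2}
 \cR_2=\langle g_1,g_1'\rangle\langle g_2,g_2'\rangle
 +\partial_{g_1}\bar\partial_{g_1'}\partial_{g_2}\bar\partial_{g_2'}
 \Phi(|w|^2)\Big|_{w=\zeta_1-\zeta_2}.
\end{equation}
By isotropy these formulas hold for all $b$, all points and all directions.

Replace $X$ by $-X$ and use \eqref{eq:OU} with $t=a/(\chi N)$. The eigenvalues
$\xi$ at time $0$ and $\xi'$ at time $a$ correspond to zeros of $p$ at
\[
 \zeta_1=(\xi,0,0,0),\qquad
 \zeta_2=\Bigl(e^{t/2}\xi'+\sqrt N\,b(e^{t/2}-1),\ \sqrt{\chi N(e^t-1)},\ 0,\ 0\Bigr).
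\]
Here $|\zeta_1-\zeta_2|^2\to u+a$, and the Jacobian $e^t$ tends to $1$. Let
$f,g,h$ be the first, third and fourth coordinate vectors, and take both lines
in direction $f$. At a zero, $\partial_gp/\partial_fp=\chi^{-1/2}\dot\lambda$,
the velocity being taken in the direction $X^3$; likewise for $h$ and $X^4$.
Average over $X^3$ and $X^4$ using \eqref{eq:velocity}. The choices
\[
 (g_1,g_1';g_2,g_2')=(f,f;f,f),\qquad(g,f;f,g),\qquad(g,g;h,h)
\]
then produce the weights $1$, $m_{ij}(0,a)$ and $m_i(0)m_j(a)$. For these
choices \eqref{eq:R2} equals $1+(u^2\Phi'')''$, $(u\Phi'')'$ and $1+\Phi''$,
with $\Phi''$ evaluated at $u+a$. These are
\eqref{eq:main1}--\eqref{eq:main3}.
\end{proof}

\section{Counting statistics and the limiting process}

To identify the limit in law from its moments we need a tail bound. Isotropy
lets us prove it for the pencil.

\begin{lemma}\label{lem:tail}
Let $X,X'$ be independent Gaussian matrices, and let $\mathcal N$ count the
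zeros of $\psi(\eta)=P(X+\eta X'/\sqrt N)/P(X)$ in $|\eta|\le1/(2e)$. Then
$\sup_N\E e^{\mathcal N}<\infty$.
\end{lemma}

\begin{proof}
Use $K$ to bring $X$ to diagonal, or $2\times2$ block diagonal, form. Multiply
its $N$ distinct squared singular values by $M,M/2,M$ and call them
$x_1<\dots<x_N$. They have the Laguerre density proportional to
$\prod_{i<j}|x_i-x_j|^\beta e^{-\sum x_i}$. Expand $\psi$ in the principal
minors, or sub-Pfaffians, of $X'$. These are orthogonal, because $X'$ is
invariant under diagonal phases. Those of order $j$ have mean square $M^{-j}$
times $j!,\,(j+1)!,\,(2j-1)!!$, as follows from \eqref{eq:HS} with one field
and zero mean. Each of these numbers is at most $2^jj!$. With $\mathrm e_j$ the
elementary symmetric polynomials, we get for $|\eta|=1/2$
\[
 \E\bigl(|\psi(\eta)|^2\mid X\bigr)
 \le\sum_j\frac{j!}{(2N)^j}\,\mathrm e_j(x_1^{-1},\dots,x_N^{-1})
 =\int_0^\infty e^{-y}\prod_i\Bigl(1+\frac y{2Nx_i}\Bigr)dy .
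\]
The variable $Nx_1$ is standard exponential. It is independent of the
differences $x_i'=x_i-x_1$, $i\ge2$, whose density is proportional to
$\prod|x_i'-x_j'|^\beta\prod(x_i')^\beta e^{-x_i'}$. Translating all $x_i'$ by
$c>0$ shows that $\E\prod_{i\ge2}(1+c/x_i')^\beta\le e^{(N-1)c}$. Since
$\beta\ge1$,
\[
 \E\bigl(|\psi(\eta)|^2\mid x_1\bigr)
 \le\int_0^\infty e^{-y/2}\Bigl(1+\frac y{2Nx_1}\Bigr)dy=2+\frac2{Nx_1}.
\]
So $\E|\psi(\eta)|$ is bounded. By Jensen's formula and convexity,
$e^{\mathcal N}$ is at most the mean of $|\psi|$ on the circle $|\eta|=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:process}]
Use one coordinate of $\zeta$ for each increment of $\mathcal B$ in
\eqref{eq:OU}. The $n$ spectra are then the zeros of $p$ on $n$ parallel lines,
which converge to distinct lines. By Proposition \ref{prop:iso}, every joint
factorial moment density converges locally uniformly away from the set where
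two points at the same time coincide. The limits do not depend on $z_0$. They
are invariant under rotations and, by uniformity in $z_0$, under translations.

By Lemma \ref{lem:collision} and stationarity, the counts in a bounded set have
bounded moments of every order. The probability that one of the spectra has
two points in that set within distance $\delta$ is $O(\delta^2)$. By
Cauchy--Schwarz, a $\delta$-neighbourhood of the coincidence set has mass
$O(\delta)$ in each factorial moment measure. These measures therefore converge
in total variation on bounded sets. The processes are tight, and all
subsequential limits have the same moments.

By isotropy, the limiting one-time correlation functions are also the limits
of those of the zeros of $\psi$. Since
$\E e^{\mathcal N}=\sum_k(e-1)^k\E\binom{\mathcal N}k$, Fatou's lemma and Lemma
\ref{lem:tail} give an exponential moment for the limiting count in a disk of
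radius $1/(2e)$. By translation invariance and H\"older's inequality, the total
count in any bounded set at the $n$ times has some exponential moment. The
moments therefore determine the limit.

Finally, the limiting covariance has density $\pi^{-2}c_a$, with the additional
mass $\pi^{-1}\delta$ on the diagonal when $a=0$. Its integral over two copies
of the disk is \eqref{eq:counts}, by the integration by parts in
\cite[Proposition 9.1]{F}.
\end{proof}

\section{The Kramers-plane overlap law}

\begin{proof}[Proof of Theorem \ref{thm:kramers}]
Repeat the proof of Lemma \ref{lem:null} with a null plane in place of a null
vector. Now $x$ is an $(M-2)\times2$ matrix, and integrating over it gives
$|\det D|^{-4}=|\Pf D|^{-8}$. So $\delta(\Pf Y)$ is a constant times the Haar
average over planes of $|\Pf D|^6\,\delta(Y|_{\rm plane})$.

Take $Y=X+b\mathbb J$, and rotate an orthonormal basis $u_1,u_2$ of the plane
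to the first two coordinates. Then $\omega=|u_1^T\mathbb Ju_2|^2$ equals
$1/\mathcal O_K$ \cite[Proposition 7.1]{F}. Its Haar density is proportional to
$(1-\omega)^{M-3}$. The Gaussian density of $Y|_{\rm plane}$ at zero is
proportional to $e^{-Mb^2(2-\omega)}$. The Kac--Rice factor is
$|\partial_{\mathbb J}\Pf Y|^2=\omega|\Pf D|^2$.

The mean of $D$ has one pair of singular values $b\sqrt\omega$, and all the
others equal $b$. We compute $\E|\Pf D|^8$ from \eqref{eq:HS}, with no border
and a real $4\times4$ field. For $N\ge2$ the density of $\omega$, given an
eigenvalue at $z_0$, is thus exactly proportional to
\begin{equation}\label{eq:kramers}
 \omega(1-\omega)^{2N-3}e^{2Nb^2\omega}\,
 \bigl\langle\det(b^2\omega+QQ^T)\bigr\rangle,\qquad0<\omega<1 .
\end{equation}
The brackets denote the average with weight
$\det(b^2+QQ^T)^{N-2}e^{-N\Tr QQ^T}$. By Laplace's method they tend to
$(\chi+b^2\omega)^4$, uniformly in $\omega$. Put $y=2N\chi\omega=1/m_i$. After
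multiplication by $2N\chi^{-3}$, \eqref{eq:kramers} tends to $ye^{-y}$ and is
bounded by $Cye^{-y}$. Dominated convergence gives convergence in total
variation, and convergence of $\E y^{-q}$ for $q<2$.
\end{proof}

\section{Discussion}

The variable $u+a$ is a squared distance in $\C^d$, and
\eqref{eq:main1}--\eqref{eq:main3} are three components of the single tensor
\eqref{eq:R2}. Hermitian level statistics enter through \eqref{eq:exact}, which
holds before any limit is taken.

The results are confined to Gaussian matrices in the bulk. At the edge the
saddle in Lemma \ref{lem:border} degenerates and the bound \eqref{eq:decay} is
lost. For $k\ge3$ the functions $\cR_k$ are finite-dimensional integrals that
we have not evaluated. Theorem \ref{thm:process} concerns unlabelled spectra at
finitely many times, and does not follow individual eigenvalue trajectories.

\appendix
\section{Laplace transforms of the form factors}\label{app}

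The form factors of the circular ensembles, with Kramers pairs counted once,
are as follows \cite{HKSSZ}. For $\beta=2$, $S_N(j)=\min(j,N)$. For $\beta=1$,
\[
 S_N(j)=2j-\sum_{l=1}^j\frac j{l+(N-1)/2}\ \ (j\le N),\qquad
 S_N(j)=2N-\sum_{l=1}^N\frac j{l+j-(N+1)/2}\ \ (j\ge N).
\]
For $\beta=4$,
\[
 S_N(j)=\frac j2+\frac j4\sum_{l=1}^j\frac1{N+1/2-l}\ \ (j\le2N),\qquad
 S_N(j)=N\ \ (j\ge2N).
\]
With $j=\lceil N\tau\rceil$, the ratio $S_N(j)/j$ is at most
$C(1+|\log|1-\tau||)$. For $\tau\ne1$ it tends to $\mathsf S_\beta(\tau)/\tau$,
where
\begin{align*}
 \mathsf S_2(\tau)&=\min(\tau,1),\\
 \mathsf S_1(\tau)&=2\min(\tau,1)
   -\tau\bigl[\log(2\tau+1)-\1_{\tau>1}\log(2\tau-1)\bigr],\\
 \mathsf S_4(\tau)&=\tfrac12\min(\tau,2)-\tfrac\tau4\,\1_{\tau<2}\log|1-\tau| .
\end{align*}
By dominated convergence,
\[
 \Phi_N'(s)=-\frac1N\sum_j\frac{S_N(j)}je^{-js/N}\longrightarrow
 -\int_0^\infty\frac{\mathsf S_\beta(\tau)}\tau e^{-s\tau}d\tau
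\]
locally uniformly in $\Re s>0$, and hence with all derivatives. To prove
\eqref{eq:Phi} it remains to check that
$\int_0^\infty\mathsf S_\beta(\tau)e^{-s\tau}d\tau=\cK_\beta(s)$.

For $\beta=2$ this is immediate. For $\beta=1$, the Laplace transform of
$\log(2\tau+1)$ is $e^{s/2}E_1(s/2)/s$, and the second logarithm is the
translate of the first by one. The transform of $\mathsf S_1$ is therefore
\[
 2\cK_2(s)+\frac d{ds}\Bigl[\frac{2\sinh(s/2)}sE_1(s/2)\Bigr]=\cK_1(s).
\]
For $\beta=4$, we have
$\int_0^2\log|1-\tau|\,e^{-s\tau}d\tau=-2e^{-s}\Shi(s)/s$. The transform of
$\mathsf S_4$ is therefore
\[
 \frac{1-e^{-2s}}{2s^2}-\frac12\frac d{ds}\Bigl[\frac{e^{-s}\Shi(s)}s\Bigr]=\cK_4(s).
\]

\begin{thebibliography}{99}\small
\bibitem{AFS} G. Akemann, Y. V. Fyodorov and D. V. Savin, Spectral density and
eigenvector nonorthogonality in complex symmetric random matrices,
arXiv:2511.21643.
\bibitem{BCH} P. Bourgade, G. Cipolloni and J. Huang, Fluctuations for
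non-Hermitian dynamics, preprint (2024).
\bibitem{BD} P. Bourgade and G. Dubach, The distribution of overlaps between
eigenvectors of Ginibre matrices, Probab. Theory Related Fields 177 (2020).
\bibitem{CM} J. T. Chalker and B. Mehlig, Eigenvector statistics in
non-Hermitian random matrix ensembles, Phys. Rev. Lett. 81 (1998).
\bibitem{CXLR} Z. Chen, Z. Xiao, Y. Liu and S. Ryu, Duality between the level
statistics of Hermitian and non-Hermitian random matrices, arXiv:2609.00162.
\bibitem{CXR} Z. Chen, Z. Xiao and S. Ryu, Universal eigenvector statistics of
non-Hermitian random matrices, arXiv:2609.22079.
\bibitem{FK} J. Faraut and A. Kor\'anyi, \emph{Analysis on Symmetric Cones},
Oxford University Press, 1994.
\bibitem{F18} Y. V. Fyodorov, On statistics of bi-orthogonal eigenvectors in
real and complex Ginibre ensembles, Comm. Math. Phys. 363 (2018).
\bibitem{FKR} Y. V. Fyodorov, Kac--Rice inspired approach to non-Hermitian
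random matrices, preprint (2025).
\bibitem{F} Y. V. Fyodorov, Microscopic parametric correlations and spectral
rigidity in the non-Hermitian threefold way, arXiv:2609.13434.
\bibitem{FL} Y. V. Fyodorov and B. Lacroix-A-Chez-Toine, Parametric
correlations in non-Hermitian quantum chaos: random matrix approach,
arXiv:2606.20824.
\bibitem{HKSSZ} F. Haake, M. Ku\'s, H.-J. Sommers, H. Schomerus and
K. \.Zyczkowski, Secular determinants of random unitary matrices,
J. Phys. A 29 (1996).
\bibitem{HKKU} R. Hamazaki, K. Kawabata, N. Kura and M. Ueda, Universality
classes of non-Hermitian random matrices, Phys. Rev. Research 2 (2020).
\bibitem{Kr} M. Krishnapur, From random matrices to random analytic functions,
Ann. Probab. 37 (2009).
\bibitem{MO} A. Maltsev and M. Osman, Bulk universality for complex
non-Hermitian matrices with independent and identically distributed entries,
Probab. Theory Related Fields (2025).
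\bibitem{SZ} B. Shiffman and S. Zelditch, Number variance of random zeros on
complex manifolds, Geom. Funct. Anal. 18 (2008).
\bibitem{SA} B. D. Simons and B. L. Altshuler, Universalities in the spectra of
disordered and chaotic systems, Phys. Rev. B 48 (1993).
\bibitem{XCLR} Z. Xiao, Z. Chen et al., Exact joint eigenvalue densities of
non-Hermitian random matrices are Calogero scattering states, arXiv:2609.00164.
\end{thebibliography}

\end{document}
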